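\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,epigraph}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sub}{\subseteq}
\newcommand{\wo}{\setminus}
\newcommand{\into}{\hookrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem*{Thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{Defi}{Definition}
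\newtheorem*{Rmk}{Remark}
\newtheorem*{Rmks}{Remarks}

\title[Undecidability of symplectic embeddings]{Undecidability of symplectic embeddings and generating sets of capacities for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K.~Cieliebak, H.~Hofer, J.~Latschev, and F.~Schlenk asked for generating sets of symplectic capacities, and whether capacities detect symplectic embeddings. We show that in every dimension $2n\geq10$ no algorithm decides whether one rational convex polytope symplectically embeds into another, and no algorithm approximates the optimal scaling factor. Moreover, no computable sequence of capacities generates all capacities or detects embeddings. This holds already for convex bodies, for which countable generating sets exist.

The proof is a reduction from Hilbert's tenth problem. It rests on a new obstruction to embeddings between convex bodies close to the ball, which is quadratic in the cohomology of certain subsets of projective space.
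\end{abstract}

\maketitle

\tableofcontents

\epigraph{``Wir m\"ussen wissen. Wir werden wissen.''}{David Hilbert}

\section{Introduction}
\subsection{The problem and special cases of the main results}
We begin with two consequences of the main results that need little preparation. The general statements follow in Section \ref{sec:main}.

A \emph{convex body} is a compact convex subset of $\R^{2n}=\C^n$ with $0$ in its interior. A \emph{rational polytope} is a convex body that is the convex hull of finitely many rational points. It is given to an algorithm as the list of these points. We write $X\into Y$ iff the interior of $X$ symplectically embeds into the interior of $Y$.

\begin{Defi}[capacity] A \emph{(generalized) capacity} assigns to every convex body $X\sub\R^{2n}$ a number $c(X)\in[0,\infty]$, such that $X\into Y$ implies $c(X)\leq c(Y)$, and $c(\lambda X)=\lambda^2c(X)$ for all $\lambda>0$.
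\end{Defi}
The basic example is the \emph{embedding capacity} of a convex body $X$,
\[c_X(Y):=\sup\big\{\lambda^2\,\big|\,\lambda X\into Y\big\}.\]

\begin{Defi}[generating set, complete set] A set $\G$ of capacities is \emph{generating} iff every capacity is the pointwise limit of a sequence of functions $f(c_1,\ldots,c_\ell)$, with $c_i\in\G$ and $f$ monotone and positively 1-homogeneous. It is \emph{complete} iff for all $X,Y$
\[c(X)\leq c(Y),\ \forall c\in\G\quad\Longrightarrow\quad c_X(Y)\geq1.\]
\end{Defi}
Every generating set is complete, since the inequalities on the left pass to monotone combinations and limits, and hence to $c_X$. Completeness is a weak way of saying that $\G$ detects embeddings. It is called almost order-reflexion in \cite[Appendix B]{JZ}, and is shown there to be equivalent to generation by arbitrary monotone functions of infinitely many variables.

K.~Cieliebak, H.~Hofer, J.~Latschev, and F.~Schlenk (CHLS) asked for a minimal generating set on a given symplectic category, and whether capacities detect embeddings \cite[Problem 5, Question 1]{CHLS}. The model answer is D.~McDuff's theorem that the ECH capacities, an explicit sequence, are complete for ellipsoids in dimension 4 \cite{McD}.

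In the opposite direction, D.~Joksimovi\'c and F.~Ziltener \cite{JZ} proved that on the category of all symplectic manifolds of dimension $2n\geq4$, generation by Borel functions requires more than continuum many capacities. Their argument uses disjoint unions of spherical shells. For convex bodies there is no obstruction of this kind.

\begin{Rmk}[a countable generating set] The capacities $c_P$, with $P$ a rational polytope, form a generating set. Indeed, a capacity $c$ other than the constants $0$ and $\infty$ is positive and finite, and approximating $Y$ by polytopes shows that $c(Y)=\sup_Pc(P)c_P(Y)$. The two constants are limits of multiples of one $c_P$.
\end{Rmk}

This set merely restates the embedding problem. What one wants is a set whose members can be evaluated. We call a sequence $(c_j)$ of finite capacities \emph{computable} iff there is an algorithm that, given $j$, a rational polytope $P$, and a rational $\eps>0$, returns $c_j(P)$ up to an error of at most $\eps$. No bound on the running time is imposed.

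\begin{q}\label{q} Is there a computable sequence of capacities that is generating, or at least complete?
\end{q}

In dimension at least 10 the answer is no. The reason lies in the embedding problem itself.

\begin{thm}[undecidability of symplectic embeddings]\label{thm:undec} Let $n\geq5$.
\begin{enumerate}[(i)]
\item No algorithm decides, given rational polytopes $P,Q\sub\R^{2n}$, whether $P\into Q$.
\item No algorithm computes, given $P,Q$, and a rational $\eps>0$, the number $c_P(Q)$ up to an error of at most $\eps$.
\item There is a semialgebraic convex body $X\sub\R^{2n}$, defined over $\mathbb Q$, for which the single capacity $c_X$ is not computable.
\end{enumerate}
\end{thm}

\begin{thm}[no computable generating set]\label{thm:gen} Let $n\geq5$. For every computable sequence $(c_j)$ of capacities in dimension $2n$ there are rational polytopes $P,Q$, such that
\[c_j(P)\leq c_j(Q),\ \forall j,\qquad\textrm{but}\qquad c_P(Q)<1.\]
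Thus no computable sequence is complete or generating.
\end{thm}

These appear to be the first undecidability results for symplectic embeddings of convex domains and for their capacities. Earlier work is discussed in Subsection \ref{subsec:related}. The dimensions $4,6,8$ remain open, as does the case in which the domain is a ball or an ellipsoid.

\subsection{Organization of this article}
Section \ref{sec:main} contains the two main results, the deduction of Theorems \ref{thm:undec} and \ref{thm:gen}, and the ideas of proof. In Section \ref{sec:proof:red} we prove the first main result, assuming the second. The second is proved in Section \ref{sec:proof:obs}.

\section{Main results and applications}\label{sec:main}
\subsection{Reduction from Hilbert's tenth problem}
A \emph{skew system} is a system of equations
\begin{equation}\label{eq:skew}\sum_{1\leq i<j\leq m}c^k_{ij}(a_ib_j-a_jb_i)=d_k,\qquad k=1,\ldots,l,\end{equation}
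with integer coefficients $c^k_{ij},d_k$. We call it \emph{solvable} iff it has a solution $a,b\in\Z^m$. We use the following form of the negative solution of Hilbert's tenth problem \cite{Ma}.

\begin{Thm}[{\cite[Lemma 2.1]{CKMVW}}] No algorithm decides whether a given skew system is solvable.
\end{Thm}
The solvable systems are recursively enumerable, and hence the unsolvable ones are not. From now on ``semialgebraic'' means semialgebraic and defined over $\mathbb Q$. The first main result is the following.

\begin{thm}[reduction]\label{thm:red} For every $n\geq5$ there are a semialgebraic convex body $X\sub\R^{2n}$ and an algorithm that assigns to every skew system two rational polytopes $P\supseteq X$ and $Q$, and a rational number $\lambda>1$, with the following properties.
\begin{enumerate}[(i)]
\item If the system is solvable, then a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ maps $\lambda P$ into $Q$.
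\item If the system is not solvable, then $\lambda^{-1}X\not\into Q$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:undec}] For a solvable system we have $c_X(Q)\geq c_P(Q)\geq\lambda^2$, and for an unsolvable one $c_P(Q)\leq c_X(Q)\leq\lambda^{-2}$. Each of the three algorithms would therefore decide solvability.
\end{proof}

\begin{cor}[incompleteness of effective obstructions]\label{cor:re} Let $n\geq5$ and $\mathcal R$ be a recursively enumerable set of pairs $(P,Q)$ of rational polytopes in $\R^{2n}$. Assume that for no pair in $\mathcal R$ a symplectomorphism of $\R^{2n}$ maps $P$ into $Q$. Then some pair with $c_P(Q)<1$ does not lie in $\mathcal R$.
\end{cor}
\begin{proof} Otherwise a skew system is unsolvable iff its pair lies in $\mathcal R$, and we could enumerate the unsolvable systems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}] Apply Corollary \ref{cor:re} to the set of pairs for which $c_j(P)>c_j(Q)$ for some $j$.
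\end{proof}

\begin{Rmks}\begin{itemize}
\item The last proof uses monotonicity only under global symplectomorphisms, and computability only on polytopes. Theorem \ref{thm:gen} therefore also holds for capacities on all symplectic $2n$-manifolds, and for those on the category of open subsets of $\R^{2n}$ considered by CHLS.
\item We may take for $\mathcal R$ the set of pairs for which ZFC proves that $P\not\into Q$. If ZFC proves no false statement of this form, then it fails to prove some true one.
\item Because of the factor $\lambda$, the alternative in Theorem \ref{thm:red} persists when $P$ and $Q$ are approximated by smooth strictly convex bodies. The phenomenon is not caused by corners.
\end{itemize}\end{Rmks}

\subsection{A cup product obstruction}
We abbreviate $\PP:=\C P^{n-1}$. Identifying a line with the orthogonal projection onto it makes $\PP$ a real algebraic set. We use the metric $d([z],[w]):=\dist(z,\C w)$, where $|z|=1$. It is a multiple of the Euclidean distance between the projections. Homology and cohomology have integer coefficients, and $u\in H^2(\PP)$ denotes the Euler class of the Hopf bundle, as well as its restrictions.

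For a nonempty compact set $K\sub\PP$ we denote by $K_r$ its closed $r$-neighbourhood, by $\wh K\sub\C^n$ the union of the lines in $K$, and by $\wt K$ the set of unit vectors in $\wh K$. For $0<r<1$ we define
\begin{gather*}\rho_K(z):=|z|^2+\tfrac1{24}\dist(z,\wh K)^2,\qquad X_K:=\conv\{\rho_K\leq1\},\\
Y_{K,r}:=\conv\big(\wt K\cup\{|z|^2\leq1-r^3\}\big).\end{gather*}
Both bodies lie in the closed unit ball and touch its boundary along $\wt K$. The second main result is the following.

\begin{thm}[cup product obstruction]\label{thm:obs} For every $n\geq2$ there is an $r_0>0$ with the following property. Let $K,C\sub\PP$ be nonempty and compact, $0<r\leq r_0$, and assume that
\[X_K\into\big(1+\tfrac{r^3}{100}\big)Y_{C,r}.\]
Let $V$ be the open $r$-neighbourhood of $C$, $\Sigma$ a closed connected oriented surface, and $\kappa:\Sigma\to K$ a continuous map. Then there are a class $\sigma\in H_2(V)$ and a homomorphism $\Phi:H^1(V)\to H^1(\Sigma)$, such that
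\begin{align}\label{eq:deg}\lan u,\sigma\ran&=\lan\kappa^*u,[\Sigma]\ran,\\
\label{eq:cup}\lan x\cup y,\sigma\ran&=\lan\Phi x\cup\Phi y,[\Sigma]\ran,\qquad\forall x,y\in H^1(V)\textrm{ with }u\cup y=0.
\end{align}
\end{thm}

If $\kappa$ were homotopic in $\PP$ to a map $f:\Sigma\to V$, we could take $\sigma=f_*[\Sigma]$ and $\Phi=f^*$. The theorem extracts these traces of such a map from an arbitrary symplectic embedding, which need not commute with the circle action. It is essential that $r_0$ does not depend on $K$, $C$, or the embedding.

\subsection{Ideas of proof}
A skew system is solvable iff a certain loop in a polyhedron with nilpotent fundamental group bounds a torus with one hole. This encoding is known; compare \cite{Ro,CKMVW}. We turn it into the question whether a fixed set $K\sub\PP$, which contains a torus of degree $\pm1$, can be moved close to a set $W$ that depends on the system. The polytopes approximate $X_K$ and $Y_{W_r,r}$. If an embedding exists, then \eqref{eq:cup} produces a solution.

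For the converse, the difficulty is that $r$ has to be computed in advance, while there is no computable bound on the size of a solution. A neighbourhood of $K$ of definite thickness must therefore be moved along a map of unknown complexity. We use Hamiltonians that depend on two action variables as parameters. All uncontrolled derivatives then go into the conjugate angles, where they do no harm. Hamiltonians with an action variable as a parameter, and their lifts from $\PP$ to $\C^n$, were used to construct embeddings in \cite{BH,CGH}. Wrapping long directions around a torus also occurs in L.~Polterovich's argument in \cite{Gu}.

The proof of Theorem \ref{thm:obs} is finite-dimensional. It starts from the linking argument of I.~Ekeland and H.~Hofer \cite{EH1,EH2}, applied to discrete loops in the spirit of \cite{Ch}. A family of discs attached to the closed characteristics in $\wt K$ is pushed upwards by a gradient flow and intersected with a linear subspace. This yields a surface that maps to $V$, and with degree one to $\Sigma$. Such a correspondence need not respect cup products. To prove that this one does, we compare loops of twice the period with pairs of loops, along the subspace of figure eights. This is an elementary version of the products in \cite{Vi,CS}.

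\subsection{Related results}\label{subsec:related}
D.~Cristofaro-Gardiner \cite{CG} extended McDuff's theorem to embeddings of concave into convex toric domains in dimension 4. For particular sequences of capacities, blind spots are known. E.~Kerman and Y.~Liang \cite{KL} showed that the Gutt--Hutchings capacities and the volume do not determine a smooth star-shaped domain. A.~Deutsch \cite{De} found torsion obstructions between convex toric domains that the Gutt--Hutchings and ECH capacities miss. Theorem \ref{thm:gen} shows that no effective enlargement of such a list removes all blind spots. Recognition of objects by the set of all capacities is studied in \cite{GZ}.

The Ekeland--Hofer--Zehnder capacity of a polytope is computable, by a formula of P.~Haim-Kislev \cite{HK}. K.~Leipold and F.~Vallentin \cite{LV} proved that computing it is NP-hard. P.~Seidel \cite[Corollary 6.8]{Se} and M.~McLean \cite{McL} proved undecidability of isomorphism problems for Liouville manifolds, in McLean's case for manifolds diffeomorphic to Euclidean space. Those results rely on exotic symplectic structures, whereas we only use convex subsets of the standard $\R^{2n}$.

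\section{Proof of Theorem \ref{thm:red} (reduction)}\label{sec:proof:red}
We use three standard tools. The first two are Tarski's decision procedure for first order statements about the real field, and the semialgebraic triangulation of compact semialgebraic pairs; see \cite{BCR}. The third is Stallings' theorem that every finite 2-complex is homotopy equivalent to a finite polyhedron in $\R^4$; see \cite{DR}.

The following observation will be used in this section and the next. If $z$ lies in the convex hull of a set $A$, then
\begin{equation}\label{eq:hull}\exists y\in A:\quad|y-z|^2+1-|y|^2\leq1-|z|^2.\end{equation}
Indeed, the left hand side is affine in $y$, and equality holds at $y=z$. For $A=\{\rho_K\leq1\}$ we have $\dist(z,\wh K)\leq|y-z|+\sqrt{24(1-|y|^2)}$. By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{eq:XK}\dist(z,\wh K)\leq5\sqrt{1-|z|^2},\qquad\forall z\in X_K.\end{equation}

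\subsection{The set $K$ and uniform shears}
Let $n\geq5$. We map the closed unit ball of $\C^{n-1}$ to $\PP$ by $y\mapsto[\sqrt{1-|y|^2}:y]$. On the open ball this is a Darboux chart for the reduced symplectic form, whose image is the complement of a hyperplane. We write
\[y=(y_1,y_2,x),\qquad x=(x_1,x_2,\ldots)\in\C^{n-3}\supseteq\C^2,\qquad\mu(y):=(|y_1|^2,|y_2|^2).\]

We fix a compact semialgebraic surface $S\sub(0,\infty)^2\times\C^{n-3}$, homeomorphic to a torus with one hole, with the following properties. On $S$ we have $x_1=0$ and $\mu_1+\mu_2+|x|^2<1$, and $S$ lies in a smooth surface on which the projection $(\mu,x)\mapsto\mu$ is a local diffeomorphism. To obtain it, view $\mu$ as a complex number and consider the compactified elliptic curve $x_2^2=\mu^3-\mu$. Remove the interior of a semialgebraic disc that contains the four ramification points of $\mu$ in its interior. Then rescale and translate.

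We also fix a semialgebraic collar $\iota:S^1\times[0,2]\to S$ with $\iota(S^1\times\{0\})=\partial S$, and put $S_t:=S\wo\iota(S^1\times[0,t))$. For $p=(\mu_p,x_p)\in S$ and $v\in\C^{n-3}$ we define the 2-torus
\[T(p,v):=\big\{y\,\big|\,\mu(y)=\mu_p,\ x=x_p+v\big\}.\]
We identify $p$ with the point of $T(p,0)$ at which $y_1,y_2>0$. Let $\Delta\sub\PP$ be the image of the annulus
\[\big\{(1-t)\,\iota(\zeta,0)+t\,(0,0,\zeta,0,\ldots,0)\,\big|\,\zeta\in S^1,\ t\in[0,1]\big\}.\]
On the annulus we have $x_1=t\zeta$, and the circle $t=1$ is mapped to a single point $o$. Hence $\Delta$ is an embedded disc, which meets the tori $T(p,0)$ only in $\partial\Delta=\partial S$. We define
\[K:=\Delta\cup\bigcup_{p\in S}T(p,0),\qquad\Sigma:=\Delta\cup S\sub K,\qquad X:=X_K.\]
These sets are semialgebraic, and $\Sigma$ is a torus. In the closed ball, the union of $S$ and the annulus has the same boundary as the unit disc of the $x_1$-axis, which is mapped onto a projective line. Since the ball is contractible, it follows that
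\begin{equation}\label{eq:Sigma}\lan u,[\Sigma]\ran=\pm1.\end{equation}

We fix a rational $\eps>0$ so small that the tori $T(p,v)$ with $p\in S$, $|v|\leq4\eps$ lie in the open ball and are pairwise disjoint, and that those with $p\in S_1$ miss $\Delta$. This is possible, since $S$ is compact and $p\mapsto\mu_p$ is locally injective. For a map $\phi:S\to\C^{n-3}$ with support in $S_1$ and $|\phi|\leq\eps$ we define
\[K^\phi:=\Delta\cup\bigcup_{p\in S}T(p,\phi(p)).\]

\begin{lemma}[uniform shears]\label{le:shear} There are constants $C_1,r_1>0$, such that for every smooth $\phi$ as above there is a Hamiltonian diffeomorphism $h$ of $\PP$ satisfying
\[h(K_t)\sub(K^\phi)_{C_1t},\qquad\forall t\in(0,r_1].\]
\end{lemma}
The point is that the constants do not depend on the derivatives of $\phi$.

\begin{proof}[Proof of Lemma \ref{le:shear}] The tori $T(p,v)$ with $p\in S\wo\partial S$, $|v|<4\eps$ form an open set $\T$. On it $p$, $v$, and the arguments of $y_1,y_2$ are smooth coordinates. We choose a smooth function $\beta$ that equals 1 on $[0,2\eps]$ and 0 on $[3\eps,\infty)$, and define
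\[H:=\beta(|v|)\,\lan-i\phi(p),v\ran\]
on $\T$, using the real inner product. Its support lies in the compact set $\T_1:=\{p\in S_1,\ |v|\leq3\eps\}$. We extend $H$ by 0 and let $h$ be the time-one map of $i\nabla H$.

Since $H$ does not depend on the two arguments, its flow preserves $\mu$, and hence $p$. Where $|v|\leq2\eps$, we have $\dot v=\phi(p)$. It follows that
\[h(T(p,v))=T(p,v+\phi(p)),\qquad\textrm{if }|v|\leq\eps.\]

Let $K'$ be the union of the tori $T(p,0)$ with $p\in S_{1/2}$, and $K''$ the closure of $K\wo K'$. The set $K'$ is a compact subset of $\T$. Hence for small $t$ every point of $K'_t$ lies on a torus $T(p,v)$ with $|v|\leq\mathrm{const}\cdot t$. Its image lies within $C_1t$ of $T(p,\phi(p))$. The set $K''$ is compact, disjoint from $\T_1$, and contained in $K^\phi$. Hence for small $t$ the map $h$ fixes $K''_t$ pointwise. None of these bounds involves $\phi$. This proves Lemma \ref{le:shear}.
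\end{proof}

\subsection{The algorithm}
Let a skew system \eqref{eq:skew} be given. We define the group $\Pi:=\Z^m\times\Z^l$ with the product
\[(a,t)(b,t'):=\Big(a+b,\ t+t'+\Big(\sum\nolimits_{i<j}c^k_{ij}a_ib_j\Big)_k\Big).\]
Its commutators are
\begin{equation}\label{eq:comm}[(a,t),(b,t')]=\Big(0,\Big(\sum\nolimits_{i<j}c^k_{ij}(a_ib_j-a_jb_i)\Big)_k\Big).\end{equation}
Thus the system is solvable iff the central element $(0,d)$, $d=(d_1,\ldots,d_l)$, is a commutator. The relations \eqref{eq:comm} among the $m+l$ standard generators form a finite presentation of $\Pi$.

\textbf{Step 1.} We find a connected polyhedron $M\sub\C^2\cap\{|v|<\eps\}$ with rational vertices, an isomorphism $\pi_1(M)\cong\Pi$, and a semialgebraic edge loop $\gamma:S^1\to M$ representing $(0,d)$. They exist by Stallings' theorem. They can be found by running through all rational simplicial complexes and all finite sequences of Tietze transformations. We define the compact semialgebraic set
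\[W:=\Delta\ \cup\bigcup_{p\in S_2,\ v\in M}T(p,v)\ \cup\bigcup_{\zeta\in S^1,\ t\in[0,2]}T\big(\iota(\zeta,t),\,\max\{t-1,0\}\gamma(\zeta)\big).\]

\textbf{Step 2.} We fix once and for all a rational $r_2\in(0,\min\{r_0,\frac12\}]$, such that
\begin{equation}\label{eq:r}6r^{3/2}\leq r_1,\qquad6C_1r^{3/2}\leq r/2,\qquad\forall r\in(0,r_2].\end{equation}
It does not depend on the system. We find a rational $r\in(0,r_2]$ and a continuous semialgebraic retraction $\varrho:W_{2r}\to W$ satisfying $d(y,\varrho(y))<1$ for all $y$. They exist, since $(\PP,W)$ can be triangulated. They can be found by running through all numbers $r$ and all formulas for the graph of $\varrho$, and applying Tarski's procedure. We put
\[\delta:=r^3,\qquad Y:=Y_{W_r,r},\qquad\lambda:=1+\delta/500.\]

\textbf{Step 3.} The bodies $X$ and $Y$ are semialgebraic. Searching in the same way, we find rational polytopes with
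\[X\sub P\sub\lambda X,\qquad\lambda^2Y\sub Q\sub\lambda^3Y.\]

\subsection{Correctness of the algorithm}
\begin{proof}[Proof of Theorem \ref{thm:red}] \textbf{(i):} Assume that the system is solvable. Then $\gamma$ represents a commutator. Viewed as a map on $\partial S_2$, it therefore extends to a continuous map $S_2\to M$. Extending further by $\max\{t-1,0\}\gamma(\zeta)$ on the collar, we obtain a continuous map $\phi_0$ with $K^{\phi_0}\sub W$. We approximate $\phi_0$ uniformly by a smooth map $\phi$ with support in $S_1$, such that $|\phi|\leq\eps$ and $K^\phi\sub W_{r/2}$. By Lemma \ref{le:shear} and \eqref{eq:r} we have
\begin{equation}\label{eq:hK}h\big(K_{6\sqrt\delta}\big)\sub W_r.\end{equation}

Let $H$ be the Hamiltonian of $h$. We multiply $|z|^2H([z])$ by a function of $|z|$ that has compact support in $(0,\infty)$ and equals 1 near $[\frac12,1]$. The resulting Hamiltonian diffeomorphism $\Psi$ of $\C^n$ preserves $|z|$ and satisfies $[\Psi(z)]=h([z])$ for $\frac12\leq|z|\leq1$.

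Let $z\in X$. If $|z|^2\leq1-\delta$, then $\Psi(z)\in Y$, since $\Psi$ preserves the norm. Otherwise \eqref{eq:XK} gives $[z]\in K_{6\sqrt\delta}$. By \eqref{eq:hK} the point $\Psi(z)$ then lies on a segment from 0 to $\wt{W_r}$, hence in $Y$. Thus $\Psi(X)\sub Y$. A rescaling of $\Psi$ maps $\lambda P\sub\lambda^2X$ into $\lambda^2Y\sub Q$. This proves (i).

\textbf{(ii):} Assume that $\lambda^{-1}X\into Q$. We show that the system is solvable. Since $\lambda^4<1+\delta/100$, Theorem \ref{thm:obs} applies with $C=W_r$ and the inclusion of $\Sigma$ in $K$. We obtain $\sigma$ and $\Phi$, and we have $V\sub W_{2r}$.

Let $\Delta'$ be the union of $\Delta$ and the collar, and $M'$ the space obtained by attaching the disc $\Delta'$ to $M$ along $\gamma$. We define a continuous map $f:W\to M'$ on the three pieces of $W$. It is the identity on $\Delta$, sends $T(p,v)$ to $v\in M$ on the second piece, and sends $T(p,v)$ to $p\in\Delta'$ on the third. Let $e\in H^2(M')$ be the image of a generator of $H^2(M',M)\cong\Z$.

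\begin{claim}\label{claim:u} On $V$ we have $u=\pm(f\varrho)^*e$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:u}] The set $W\wo\{o\}$ lies in the chart, so $u|W$ comes from $H^2(W,W\wo\{o\})\cong\Z$. The image of a generator of this group is $\pm f^*e$. Hence $u|W$ is a multiple of $f^*e$, and by \eqref{eq:Sigma} the factor is $\pm1$. The lines $y$ and $\varrho(y)$ are never orthogonal, so orthogonal projection identifies the tautological bundle with its pullback under $\varrho$. Therefore $\varrho^*u=u$. This proves Claim \ref{claim:u}.
\end{proof}

Let $\sigma':=(f\varrho)_*\sigma\in H_2(M')$. By Claim \ref{claim:u}, \eqref{eq:deg}, and \eqref{eq:Sigma} we have $\lan e,\sigma'\ran=\pm1$. The homomorphisms $\Pi\ni(a,t)\mapsto a_i$ vanish on $(0,d)$ and thus define classes $\xi_i\in H^1(M')$. We have $e\cup\xi_j=0$, since this product comes from $H^3(M',M)=0$. Hence \eqref{eq:cup} applies to the pullbacks of $\xi_i$ and $\xi_j$. Let $(a_i,b_i)\in\Z^2$ be the coordinates of $\Phi(f\varrho)^*\xi_i$ in a symplectic basis of $H^1(\Sigma)$. We obtain
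\begin{equation}\label{eq:ab}\lan\xi_i\cup\xi_j,\sigma'\ran=a_ib_j-a_jb_i.\end{equation}

On the other hand, $\sigma'$ is the sum of $\pm\Delta'$ and a 2-chain in $M$. Since $M$ is connected, it is represented by a closed oriented surface consisting of $\Delta'$ and a connected surface in $M$ with boundary $\gamma$. Standard generators of the latter give elements $\alpha_s,\beta_s\in\Pi$ with
\[\prod_s[\alpha_s,\beta_s]=(0,\pm d),\qquad\lan\xi_i\cup\xi_j,\sigma'\ran=\sum_s\big(\xi_i(\alpha_s)\xi_j(\beta_s)-\xi_j(\alpha_s)\xi_i(\beta_s)\big).\]
Combining this with \eqref{eq:comm} and \eqref{eq:ab}, we get $\sum_{i<j}c^k_{ij}(a_ib_j-a_jb_i)=\pm d_k$, with a sign independent of $k$. Hence $(a,b)$ or $(b,a)$ solves \eqref{eq:skew}. This proves (ii) and Theorem \ref{thm:red}.
\end{proof}

\section{Proof of Theorem \ref{thm:obs} (cup product obstruction)}\label{sec:proof:obs}
We assume the hypotheses of the theorem and put $\delta:=r^3$. In this section $O(\cdot)$ refers to constants that depend only on $n$. We will impose finitely many smallness conditions on $r$, again depending only on $n$. They define $r_0$.

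\subsection{A path of Hamiltonians}
We define the circle-invariant functions and set
\[G(z):=\min\big\{\delta,\ r^2\dist(z,\wt C)\big\},\qquad H_Y(z):=|z|^2-1-\tfrac\delta{20}+G(z),\qquad U:=\{G<\delta\}.\]
The function $G$ is $r^2$-Lipschitz. The set $U$ is the open $r$-neighbourhood of $\wt C$. It does not contain 0, and it projects into $V$.

If $z\in Y_{C,r}$ and $|z|^2>1-\delta$, then \eqref{eq:hull} gives $\dist(z,\wt C)\leq\sqrt\delta$. Hence $|z|^2+G\leq1+\delta\sqrt r$ on $Y_{C,r}$. For small $r$ it follows that $H_Y<0$ on $(1+\frac\delta{90})Y_{C,r}$.

After a slight rescaling, the given embedding maps a neighbourhood of $X_K$ into this set. By the extension after restriction principle \cite{EH1}, a symplectic embedding of a neighbourhood of a convex body agrees on that body with a compactly supported Hamiltonian diffeomorphism. Thus there is a compactly supported Hamiltonian isotopy $(\phi_s)_{s\in[0,1]}$, starting at the identity, with $H_Y\circ\phi_1<0$ on $X_K$.

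We choose a positively 2-homogeneous function $\rho\leq\rho_K$ that is smooth and positive away from 0, and a number $\eps\in(0,\delta]$, such that
\begin{equation}\label{eq:eps}H_Y\circ\phi_1\leq-2\eps\qquad\textrm{on }\{\rho\leq1+2\eps\}.\end{equation}
This holds if $\rho$ is close to $\rho_K$ and $\eps$ is small. Let $|t|_\eps$ equal $|t|$ for $|t|\geq\eps$, and $(t^2+\eps^2)/(2\eps)$ otherwise. With $t_+:=\max\{t,0\}$ we define the convex functions
\[h_s(t):=t-1+\delta|t-1|_\eps+\delta^2(t-2)_+^2+sT\big(|t-1|-\eps\big)_+^2.\]
We choose $T>0$ so large that $h_1\circ\rho\geq H_Y\circ\phi_1$. Where $|\rho-1|\leq2\eps$, this holds by \eqref{eq:eps}. Elsewhere it holds for large $T$, since $H_Y\circ\phi_1$ grows only linearly in $\rho$. We put
\[H_s:=h_{2s}\circ\rho\quad(0\leq s\leq\tfrac12),\qquad H_s:=h_1\circ\rho\circ\phi_{2s-1}^{-1}\quad(\tfrac12\leq s\leq1).\]
These functions have locally Lipschitz gradients. Since $h_0$ is increasing, we have
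\begin{equation}\label{eq:ends}H_0\leq\rho_K-1+\delta|\rho_K-1|+\delta^2(1+\rho_K^2),\qquad H_1\geq H_Y.\end{equation}
There are constants $c',C'>0$, which may depend on all the data, such that for all $s$
\begin{equation}\label{eq:growth}\min\big\{H_s,\ \tfrac12\lan\nabla H_s,z\ran-H_s\big\}\geq c'|z|^4-C',\qquad|\nabla H_s|\leq C'(1+|z|^3).\end{equation}

By an \emph{orbit} of $H_s$ we mean a $4\pi$-periodic solution of $\dot z=\frac i2\nabla H_s(z)$. Its \emph{action} is the mean value of $\lan iz,\dot z\ran-H_s(z)=\frac12\lan\nabla H_s(z),z\ran-H_s(z)$.

\begin{lemma}[levels]\label{le:levels} There are numbers
\[a\in(1-0.7\delta,1-0.6\delta),\quad a'\in(1-0.2\delta,1-0.1\delta),\quad b\in(1+0.1\delta,1+0.2\delta)\]
that are not the action of any orbit of any $H_s$. They satisfy $2a'-b>a$.
\end{lemma}
\begin{proof} Symplectomorphisms of $\C^n$ preserve actions, so it suffices to consider $h_s\circ\rho$. Along an orbit $\rho$ is constant, and the action is $\rho h_s'(\rho)-h_s(\rho)$. This expression is nondecreasing in $\rho$ and equals $1\pm\delta$ at $\rho=1\pm\eps$. Hence orbits with action in $(1-\delta,1+\delta)$ lie in the shell $|\rho-1|<\eps$. There $h_s\circ\rho$ agrees with a compactly supported smooth Hamiltonian that does not depend on $s$. The set of actions of such a Hamiltonian is compact and nowhere dense \cite[Section 5.2]{HZ}. This proves Lemma \ref{le:levels}.
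\end{proof}

\subsection{Discrete loops}
Let $N\geq1/\delta$ be odd and $k\in\{1,2\}$. We denote by $E_k$ the space of maps $z=q+ip$ from the grid $\frac{2\pi}N\Z/2\pi k\Z$ to $\C^n$. We equip it with the $L^2$-norm $\|\cdot\|$ of the uniform probability measure on the grid, and define
\[Dp(t):=\frac{p(t+2\pi/N)-p(t)}{2\sin(\pi/N)},\qquad R_k(z):=2\lan q,Dp\ran-\|z\|^2.\]
Let $\hat z_m=(\hat q_m,\hat p_m)$, $-\frac{kN}2<m\leq\frac{kN}2$, be the Fourier coefficients of $(q,p)$ with respect to $e^{imt/k}$. The operator $D$ multiplies the $m$-th coefficient by a number $d_m$, where
\[|d_m|=\frac{|\sin(\pi m/kN)|}{\sin(\pi/N)}\geq\frac{|m|}\pi,\qquad d_m\to\frac{im}k\quad(N\to\infty).\]
Each $m$ contributes the two eigenvalues $\pm|d_m|-1$ to $R_k$, each $n$ times. Let $E_k=E_k^-\oplus E_k^0\oplus E_k^+$ be the splitting by the sign of the eigenvalue. Since $N\geq7$, all nonzero eigenvalues have modulus at least $\frac13$. We have $\dim E_k^+=n(kN-2k-1)$. The kernel $E_k^0$ consists of the loops
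\[e(\xi)(t):=\operatorname{Re}\big(e^{i(t+\pi/N)}\xi\big)+i\operatorname{Im}\big(e^{it}\xi\big),\qquad\xi\in\C^n.\]
They satisfy $|e(\xi)(t)-e^{it}\xi|\leq\pi\delta|\xi|$. For $z\in E_1$ we denote by $\pr^+z$ the $E_1^+$-component, and by $e(\zeta(z))$ the $E_1^0$-component. This defines a linear map $\zeta:E_1\to\C^n$.

\emph{Circle action.} We identify $z\in E_1$ with its interpolating trigonometric polynomial. Time shift then defines an orthogonal $S^1$-action on $E_1$ that preserves $R_1$. The maps $e$ and $\zeta$ are equivariant, and $E_1^+$ contains no nonzero fixed vector. For $\theta\in[0,1]$ let $\nu_\theta$ be $1-\theta$ times the grid measure plus $\theta$ times the normalized Lebesgue measure. Since $N$ is odd, we have $\int|z|^2d\nu_\theta=\|z\|^2$. Integrals and $L^4$-norms $\|\cdot\|_4$ refer to $\nu_\theta$ on $E_1$, and to the grid measure on $E_2$.

\emph{Figure eights.} Restricting $z\in E_2$ to $[0,2\pi)$ and $[2\pi,4\pi)$, we identify it with a pair $(z',z'')\in E_1\times E_1$. We define
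\[\bar R(z):=\tfrac12\big(R_1(z')+R_1(z'')\big),\qquad\bar E^+:=E_1^+\times E_1^+,\qquad\ell(z):=p(0)-p(2\pi)\in\R^n.\]
Directly from the definitions, we have
\begin{equation}\label{eq:eight}R_2=\bar R\ \textrm{ on }\ker\ell,\qquad E_2^0\sub\ker\ell,\qquad\dim E_2^+=n+\dim\bar E^+.\end{equation}

\emph{Positive vectors.} Let $R$ be one of the forms $R_1,R_2,\bar R$. We call $w$ \emph{$R$-positive} iff
\[\|w\|^2\leq3R(w),\qquad\|w\|_4^2\leq C_0R(w).\]
Here $C_0$ is an absolute constant, chosen so that the elements of $E_1^+,E_2^+,\bar E^+$ are positive for $R_1,R_2,\bar R$, respectively. It exists, since for $w\in E_k^+$ we have $R_k(w)\geq\frac1{4\pi}\sum|m||\hat w_m|^2$, while the Hausdorff--Young and H\"older inequalities give
\[\|w\|_4^2\leq\Big(\sum|\hat w_m|^{4/3}\Big)^{3/2}\leq\Big(\sum_{m\neq0}m^{-2}\Big)^{1/2}\sum|m||\hat w_m|^2.\]

\emph{Action functionals.} We define
\begin{align*}A^\theta_s(z)&:=R_1(z)+\int\big(|z|^2-H_s(z)\big)d\nu_\theta&&\textrm{on }E_1,\\
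B_s(z)&:=R_2(z)+\int\big(|z|^2-H_s(z)\big)&&\textrm{on }E_2,\\
\bar A_s(z)&:=\tfrac12\big(A^0_s(z')+A^0_s(z'')\big)&&\textrm{on }E_2.
\end{align*}
Then $A^1_s$ is $S^1$-invariant, and $B_s=\bar A_s$ on $\ker\ell$. The parameter $\theta$ connects these two structures.

\begin{lemma}[flows]\label{le:flows} For large $N$ there are continuous families of homeomorphisms $\psi^\theta_s$ of $E_1$ and $\chi_s$ of $E_2$, equal to the identity for $s=0$, with the following properties. The maps $\psi^1_s$ are $S^1$-equivariant. For every $z$ and $c\in\{a,a',b\}$, once one of the functions
\[s\mapsto A^\theta_s(\psi^\theta_sz),\qquad s\mapsto B_s(\chi_sz)\]
is greater than $c$, it stays greater than $c$.
\end{lemma}
\begin{proof} We first show that for large $N$ the numbers $a,a',b$ are regular values of all $A^\theta_s$ and $B_s$. Otherwise there is a sequence of critical points $z$ with a fixed value $c\in\{a,a',b\}$, with $N\to\infty$ and varying $s,\theta$. Differentiating in the radial direction and in the Fourier modes, we obtain
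\begin{gather}\label{eq:crit value}c=\int\big(\tfrac12\lan\nabla H_s(z),z\ran-H_s(z)\big),\\
\label{eq:crit}2d_m\hat p_m=\int\partial_qH_s(z)e^{-imt/k},\qquad2\overline{d_m}\hat q_m=\int\partial_pH_s(z)e^{-imt/k}.\end{gather}
By \eqref{eq:crit value} and \eqref{eq:growth}, $z$ is bounded in $L^4$, and $\nabla H_s(z)$ in $L^{4/3}$. We apply the Hausdorff--Young inequality to the grid part and the Lebesgue part of the integrals in \eqref{eq:crit}. It follows that $(m\hat z_m)_m$ is bounded in $\ell^4$. By H\"older's inequality the sequences $(\hat z_m)_m$ are therefore precompact in $\ell^1$.

Hence along a subsequence $s$ converges and the Fourier series converge uniformly. The measures converge weakly to the normalized Lebesgue measure. By \eqref{eq:crit} the limit is an orbit, and by \eqref{eq:crit value} its action is $c$. This contradicts Lemma \ref{le:levels}.

We now fix a large $N$. By \eqref{eq:growth} the functionals tend to $-\infty$ as $\|z\|\to\infty$, uniformly in $s,\theta$. On the three levels the norms of the gradients are therefore bounded below, and the $s$-derivatives are bounded. We multiply the gradients by a large constant, cut them off far away by a function of $\|z\|$, and let $\psi^\theta_s,\chi_s$ be the flows of these $s$-dependent vector fields. The two functions in the statement then have positive (one-sided) derivatives wherever they equal $c$. This proves Lemma \ref{le:flows}.
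\end{proof}

\subsection{Estimates at the ends of the path}
\begin{lemma}[lower bound]\label{le:lower} Let $(A,R)$ be one of the pairs $(A^\theta_0,R_1)$, $(B_0,R_2)$, $(\bar A_0,\bar R)$. Let $\xi\in\wh K$ with $|\xi|\leq1$, and let $w$ be $R$-positive with $R(w)\leq1$. Then
\[A(e(\xi)+w)>a'\quad\textrm{if }|\xi|=1,\qquad A(e(\xi)+w)>b\quad\textrm{if }R(w)\geq\tfrac12.\]
\end{lemma}
\begin{proof} We put $z:=e(\xi)+w$ and $v(t):=z(t)-e^{it}\xi$. Then
\[R(z)=R(w),\qquad\int|v|^2\leq6R(w)+O(\delta^2),\qquad\int|v|^4=O(1).\]
Since $e^{it}\xi\in\wh K$, we have $|z|^2\leq\rho_K(z)\leq|z|^2+|v|^2/24$. Using \eqref{eq:ends}, it follows that
\[A(z)\geq1+\tfrac34R(w)-\delta\int|\rho_K(z)-1|-O(\delta^2).\]
The integral is $O(1)$, which gives the second inequality for small $r$. If $|\xi|=1$, then $|\rho_K(z)-1|\leq2|v|+2|v|^2$, so the integral is $O(\sqrt{R(w)}+\delta)$. Completing the square, we get $A(z)\geq1-O(\delta^2)>a'$. This proves Lemma \ref{le:lower}.
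\end{proof}

\begin{lemma}[upper bound]\label{le:upper} If $z\in E_1$ and $\pr^+z=0$, then
\begin{equation}\label{eq:upper}R_1(z)-\int G(z)\,d\nu_\theta\leq r^4-G(\zeta(z)).\end{equation}
Furthermore, $A^\theta_1(z)<b$, and if $A^\theta_1(z)>a$ then $\zeta(z)\in U$.
\end{lemma}
\begin{proof} We write $z=e(\xi)+w$ with $w\in E_1^-$. We have $|G(e(\xi)(t))-G(\xi)|\leq3\pi r^2\delta$. For $|\xi|\leq3$ this follows from the invariance and the Lipschitz bound of $G$, and for $|\xi|\geq3$ both terms equal $\delta$. The left hand side of \eqref{eq:upper} is thus at most
\[-\tfrac13\|w\|^2+r^2\|w\|+3\pi r^5-G(\xi)\leq r^4-G(\xi).\]
By \eqref{eq:ends} we have $A^\theta_1\leq1+\frac\delta{20}+R_1-\int G$. We may assume that $2r^4\leq\frac\delta{20}$. Hence $A^\theta_1(z)\leq1+0.1\delta-G(\xi)$, and the last two assertions follow. This proves Lemma \ref{le:upper}.
\end{proof}

\subsection{The correspondence and its multiplicativity}
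We use the following standard construction. Let $\mathcal M$ be an oriented manifold without boundary, and $F:\mathcal M\to\R^j$ a continuous map with compact zero set. Let $g$ be a continuous map from $\mathcal M$ to a vector space that sends $F^{-1}(0)$ into a given open set $\mathcal O$. The pullback under $F$ of the generator of $H^j(\R^j,\R^j\wo\{0\})$ is Poincar\'e dual to a homology class of $g^{-1}(\mathcal O)$. We denote its image under $g$ by
\[[F,g]\in H_{\dim\mathcal M-j}(\mathcal O).\]
It is represented by the zero set of a transverse smooth approximation of $F$. It depends on $g$ only through its restriction to $F^{-1}(0)$. It is invariant under homotopies of $(F,g)$ whose zeros stay in a compact set and are sent into $\mathcal O$.

Let $\wt\Sigma\to\Sigma$ be the pullback of the Hopf bundle under $\kappa$, with a smooth structure as a principal bundle. Let $\wt\kappa:\wt\Sigma\to\wt K$ be the equivariant lift of $\kappa$, and $\DD_k:=\{w\in E_k^+\,|\,R_k(w)<1\}$. On $\wt\Sigma\times\DD_1$ we define
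\[F^\theta(\omega,w):=\pr^+\psi^\theta_1\big(e(\wt\kappa\omega)+w\big),\qquad g^\theta(\omega,w):=\zeta\,\psi^\theta_1\big(e(\wt\kappa\omega)+w\big).\]
By Lemmata \ref{le:flows}, \ref{le:lower}, and \ref{le:upper}, every zero of $F^\theta$ satisfies $R_1(w)<\frac12$ and is sent into $U$ by $g^\theta$. Hence the two maps
\[(\omega,w',w'')\mapsto\big(F^\theta(\omega,w'),F^\theta(\omega,w'')\big),\qquad(\omega,w',w'')\mapsto\big(g^\theta(\omega,w'),g^\theta(\omega,w'')\big)\]
on $\wt\Sigma\times\DD_1\times\DD_1$ define a class $\mathfrak c\in H_3(U\times U)$, which does not depend on $\theta$. The next lemma is the main step.

\begin{lemma}[diagonal class]\label{le:diag} The class $\mathfrak c$ lies in the image of the map $H_3(U)\to H_3(U\times U)$ induced by the diagonal.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{le:diag}]\setcounter{claim}{0} We take $\theta=0$ and omit it. For $s\in[0,1]$ and $z=(z',z'')\in E_2$ we put $y':=\psi_1\psi_s^{-1}z'$, $y'':=\psi_1\psi_s^{-1}z''$, and
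\[\bar F_s(z):=(\pr^+y',\pr^+y''),\qquad\bar g_s(z):=(\zeta(y'),\zeta(y'')).\]

\begin{claim}\label{claim:zeros} If $\bar F_s(z)=0$, then $\bar A_s(z)\leq b$. If in addition $\bar A_s(z)>a'$, then $\bar g_s(z)\in U\times U$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:zeros}] By Lemma \ref{le:upper} we have $A_1(y'),A_1(y'')<b$. By Lemma \ref{le:flows} it follows that $A_s(z'),A_s(z'')\leq b$. If the mean of these two numbers exceeds $a'$, then each exceeds $2a'-b>a$. Then $A_1(y'),A_1(y'')>a$, and Lemma \ref{le:upper} applies again. This proves Claim \ref{claim:zeros}.
\end{proof}

For $(\omega,w)\in\wt\Sigma\times\DD_2$ we put $z:=\chi_s(e(\wt\kappa\omega)+w)$ and consider the maps
\begin{equation}\label{eq:cs}(\omega,w)\mapsto\big(\ell(z),\bar F_s(z)\big),\qquad(\omega,w)\mapsto\bar g_s(z).\end{equation}
By Lemmata \ref{le:flows} and \ref{le:lower} we have
\begin{equation}\label{eq:Bs}B_s(z)>a',\qquad\textrm{and}\qquad B_s(z)>b\quad\textrm{if }R_2(w)\geq\tfrac12.\end{equation}
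At a zero of the first map in \eqref{eq:cs} we have $B_s(z)=\bar A_s(z)$. By Claim \ref{claim:zeros} the maps \eqref{eq:cs} therefore define a class $\mathfrak c'\in H_3(U\times U)$, which does not depend on $s$. We compute it at both ends.

\begin{claim}\label{claim:start} We have $\mathfrak c'=\pm\mathfrak c$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:start}] We take $s=0$ and put $Z:=E_2^+\cap\ker\ell$. On $Z$ the form $\bar R=R_2$ is positive definite. Hence the orthogonal projection $Z\ni w\mapsto w_0\in\bar E^+$ is injective. By \eqref{eq:eight} it is an isomorphism, and $\ell|E_2^+$ is onto. Up to sign, $\mathfrak c'$ is thus given by $\bar F_0$ and $\bar g_0$, evaluated at $e(\wt\kappa\omega)+w$, for $(\omega,w)\in\wt\Sigma\times(\DD_2\cap Z)$.

For $\tau\in[0,1]$ we put $w_\tau:=(1-\tau)w_0+\tau w$. Since $\bar R(w-w_0)\leq0$, we have
\[\bar R(w_\tau)=\bar R(w_0)+\tau^2\bar R(w-w_0)\geq(1-\tau)\bar R(w_0)+\tau\bar R(w).\]
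The vectors $w_0$ and $w$ are $\bar R$-positive, and squared norms are convex. Hence $w_\tau$ is $\bar R$-positive. Let $w_\tau^*$ be its positive multiple with $\bar R(w_\tau^*)=\bar R(w)$.

We replace $w$ by $w_\tau^*$. By Lemma \ref{le:lower} and Claim \ref{claim:zeros}, all zeros of this homotopy satisfy $\bar R(w)<\frac12$ and are sent into $U\times U$. The map $w\mapsto w_0^*$ is a homeomorphism from $\DD_2\cap Z$ onto $\bar E^+\cap\{\bar R<1\}$. This set contains $\DD_1\times\DD_1$, which in turn contains $\bar E^+\cap\{\bar R<\frac12\}$. Thus for $\tau=0$ we obtain $\pm\mathfrak c$. This proves Claim \ref{claim:start}.
\end{proof}

\begin{claim}\label{claim:end} The class $\mathfrak c'$ comes from the diagonal.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:end}] We take $s=1$. The map $L:=(\ell,\bar F_1)$ is linear, and on $\Lambda:=\ker L$ we have $R_2=\bar R\leq0$. Using \eqref{eq:eight}, it follows that $E_2=\Lambda\oplus E_2^+$. We write $z=z^\leq+z^+$, with $z^\leq\in E_2^-\oplus E_2^0$ and $z^+\in E_2^+$. There is a unique $v\in E_2^+$ with $z^\Lambda:=z^\leq+v\in\Lambda$. For $\tau\in[0,1]$ we consider the maps
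\[(\omega,w)\mapsto L(\tau z^\leq+z^+),\qquad(\omega,w)\mapsto(\xi',\xi''):=\bar g_1(z^\Lambda).\]
The zeros are given by $z^+=\tau v$. For $\tau=1$ they satisfy $z=z^\Lambda$, so we recover the class $\mathfrak c'$.

At a zero we have
\[R_2(z)=R_2(z^\Lambda)-(1-\tau^2)R_2(v)\leq\bar R(z^\Lambda)-\tfrac13\|z-z^\Lambda\|^2.\]
We combine this with \eqref{eq:ends}, the Lipschitz bound for $G$, and \eqref{eq:upper} for the two halves of $z^\Lambda$. This gives
\begin{align}\label{eq:B1}B_1(z)&\leq1+\tfrac\delta{20}+R_2(z)-\int G(z)\\
\nonumber&\leq1+\tfrac\delta{20}+r^4+\bar R(z^\Lambda)-\int G(z^\Lambda)\\
\nonumber&\leq1+0.1\delta-\tfrac12\big(G(\xi')+G(\xi'')\big).
\end{align}
By \eqref{eq:Bs} it follows that $R_2(w)<\frac12$ and $G(\xi')+G(\xi'')<0.6\delta$. Hence we may compute $\mathfrak c'$ at $\tau=0$.

For $\tau=0$ a zero has the form $z=e(\xi)+z^-$, with $z^-\in E_2^-$. By \eqref{eq:Bs} and the first line of \eqref{eq:B1} we have $-R_2(z^-)<\delta/4$. Since $R_2(z^\Lambda)\leq0$, we also have $R_2(v)<\delta/4$. Therefore
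\[\tfrac12\big(|\xi'-\xi|^2+|\xi''-\xi|^2\big)\leq\|z^\Lambda-e(\xi)\|^2=\|z^-\|^2+\|v\|^2<2\delta.\]
It follows that $|\xi'-\xi''|<3\sqrt\delta\leq0.4r$, if $r$ is small. Since $\dist(\xi',\wt C)<0.6r$, the segment from $\xi'$ to $\xi''$ lies in $U$. The pairs with this property form an open subset of $U\times U$ that deformation retracts onto the diagonal. This proves Claim \ref{claim:end}.
\end{proof}
Lemma \ref{le:diag} follows from Claims \ref{claim:start} and \ref{claim:end}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]\setcounter{claim}{0} We now take $\theta=1$. The maps $F^1$ and $g^1$ are equivariant, and $S^1$ acts freely on $\wt\Sigma\times\DD_1$. Thus $F^1$ is a section of a vector bundle over the quotient, and it has an equivariant transverse smooth approximation. Its zero set $\wt\Gamma$ is a principal circle bundle over a closed oriented surface $\Gamma$. The projection to the first factor and the map $g^1$ are equivariant. They induce
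\[\wt f:\wt\Gamma\to\wt\Sigma,\quad\wt g:\wt\Gamma\to U,\qquad f:\Gamma\to\Sigma,\quad g:\Gamma\to V.\]

\begin{claim}\label{claim:degree} The map $\wt f$, and hence $f$, has degree $\pm1$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:degree}] Up to sign, this is the degree of the map
\[\partial\DD_1\to E_1^+\wo\{0\},\qquad w\mapsto\pr^+\psi^1_1(e(\xi)+w),\]
where $\xi=\wt\kappa\omega$ for any $\omega$. By Lemmata \ref{le:flows}, \ref{le:lower}, and \ref{le:upper} no zero appears when we shrink $\xi$ to 0. For $\xi=0$ the map is equivariant.

An equivariant self-map of the sphere $S^{2j-1}$ of a circle representation without nonzero fixed vectors has degree 1. To see this, we may assume that the map is smooth. Consider the invariant one-forms $\eta$ that equal 1 on the generator of the action. By Stokes' theorem $\int\eta\wedge(d\eta)^{j-1}$ is the same for all of them. It is nonzero, since one of them is a contact form. Pullback by the map preserves this set of forms, so the degree is 1. This proves Claim \ref{claim:degree}.
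\end{proof}

We orient $\Gamma$ so that $f$ has degree 1. Denoting by the index $!$ the pushforward in cohomology, we define
\[\sigma:=g_*[\Gamma],\qquad\Phi:=f_!g^*:H^*(V)\to H^*(\Sigma),\qquad\wt\Phi:=\wt f_!\wt g^*:H^*(U)\to H^*(\wt\Sigma).\]
The classes $g^*u$ and $f^*\kappa^*u$ both equal the Euler class of $\wt\Gamma$. This proves \eqref{eq:deg}.

In the rest of the proof the signs depend on the degrees of the classes, but not on the classes themselves. The class $\mathfrak c$ is the image under $\wt g\times\wt g$ of the homological preimage of the diagonal under $\wt f\times\wt f$. Hence for $\alpha,\beta\in H^*(U)$ of total degree 3 we have
\[\lan\alpha\times\beta,\mathfrak c\ran=\pm\lan\wt\Phi\alpha\cup\wt\Phi\beta,[\wt\Sigma]\ran.\]
By Lemma \ref{le:diag} the left hand side equals $\lan(\alpha\cup\beta)\times1,\mathfrak c\ran$. Since $\wt\Phi1=1$, it follows that
\begin{equation}\label{eq:mult}\wt\Phi\alpha\cup\wt\Phi\beta=\pm\wt\Phi(\alpha\cup\beta).\end{equation}

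Let $x,y\in H^1(V)$ with $u\cup y=0$. We denote all circle bundle projections by $\pi$. By the Gysin sequence of the Hopf bundle over $V$, there is a class $\beta$ of degree 2 on its total space with $\pi_!\beta=y$. We put $\alpha:=\pi^*x$, and pull both classes back to $U$ by the radial projection. Since $\wt f$ and the normalization of $\wt g$ are bundle maps, we have $\wt\Phi\pi^*=\pm\pi^*\Phi$ and $\pi_!\wt\Phi=\pm\Phi\pi_!$. Applying $\pi_!$ to \eqref{eq:mult}, we obtain
\[\lan\Phi x\cup\Phi y,[\Sigma]\ran=\pm\lan\Phi(x\cup y),[\Sigma]\ran=\pm\lan x\cup y,\sigma\ran.\]
If the sign is negative, we compose $\Phi$ with the map induced by an orientation reversing diffeomorphism of $\Sigma$. This proves \eqref{eq:cup} and completes the proof of Theorem \ref{thm:obs}.
\end{proof}

\end{document}
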